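# Asymptotic stability of every co-rotational harmonic map $\mathbb H^2\to\mathbb S^2$ under the equivariant wave map flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lawrie, Oh and Shahshahani proved that the harmonic maps $Q_\lambda:\mathbb H^2\to\mathbb S^2$ are asymptotically stable for $\lambda$ below a finite threshold. They conjectured that stability persists for all $\lambda$, although the linearized operator acquires an eigenvalue. We prove this conjecture, with scattering in the energy space and with no exceptional values of $\lambda$. The proof verifies the nonlinear Fermi golden rule at every order that occurs. It also covers the threshold resonance and the parameters at which a harmonic of the eigenfrequency lies exactly at the threshold.

## 1. Introduction

Co-rotational wave maps $\mathbb R\times\mathbb H^2\to\mathbb S^2$ solve
$$\psi_{tt}-\psi_{rr}-\coth r\,\psi_r+\frac{\sin2\psi}{2\sinh^2r}=0. \tag{1.1}$$
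Up to symmetries, the finite energy stationary solutions are $Q_\lambda=2\arctan(\lambda\tanh(r/2))$, $\lambda\ge0$. Let $\mathcal H$ be the space of pairs with $\varphi_0(\infty)=0$ and finite norm
$$\|(\varphi_0,\varphi_1)\|_{\mathcal H}^2=\int_0^\infty\Big((\partial_r\varphi_0)^2+\frac{\varphi_0^2}{\sinh^2r}+\varphi_1^2\Big)\sinh r\,dr .$$
Write $\vec\varphi=(\varphi,\varphi_t)$. The free and linearized operators are
$$L_0=-\partial_r^2-\coth r\,\partial_r+\frac1{\sinh^2r},\qquad L=L_0-\frac{2\sin^2Q_\lambda}{\sinh^2r}.$$
Both have essential spectrum $[\frac14,\infty)$. A *free wave* is a solution of $\varphi_{tt}+L_0\varphi=0$ with data in $\mathcal H$. We call $\mu\in(0,\frac12]$ a *mode* if $\mu^2$ is an eigenvalue of $L$, or if $\mu=\frac12$ and $L$ has a threshold resonance.

### Known results

Let $\lambda_*$ be the infimum of the parameters that have a mode. Lawrie, Oh and Shahshahani [1, Theorems 1.1 and 1.2] proved:

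* $\sqrt{15/8}\le\lambda_*<\infty$, and $L$ has a threshold resonance at $\lambda=\lambda_*$;
* $Q_\lambda$ is asymptotically stable for $\lambda<\lambda_*$;
* for large $\lambda$ there is a unique eigenvalue, which tends to $0$ as $\lambda\to\infty$.

They conjectured that every $Q_\lambda$ is asymptotically stable [1, Remark 3]. In [2] they extended the spectral results to higher equivariance classes and identified the verification of a Fermi golden rule as the obstacle.

The later wave map results [3, 4] concern the target $\mathbb H^2$. The Schrödinger map result [5] assumes that there is no mode. General theorems on radiation damping [6, 7, 8] assume a golden rule, or genericity of the nonlinearity, together with nondegeneracy at the threshold. To my knowledge, asymptotic stability was not known for any $\lambda\ge\lambda_*$.

### New results

If $\mu$ is a mode, define the integer $N\ge2$ by
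$$(N-1)\mu\le\tfrac12<N\mu .$$
If there is no mode, put $N=1$.

**Theorem A.** *For every $\lambda\in[0,\infty)$ there are $\alpha_0,C>0$ with the following property. If $\alpha:=\|\vec\psi(0)-(Q_\lambda,0)\|_{\mathcal H}\le\alpha_0$, then the solution of (1.1) is global, stays within $C\alpha$ of $(Q_\lambda,0)$ in $\mathcal H$, and there are free waves $\varphi_\pm$ with*
$$\|\vec\psi(t)-(Q_\lambda,0)-\vec\varphi_\pm(t)\|_{\mathcal H}\to0\qquad(t\to\pm\infty).$$
*Moreover,*
$$\int_{\mathbb R}\Big(\int_0^\infty|\psi-Q_\lambda|^2\frac{dr}{\sinh r}\Big)^Ndt\le C\alpha^2. \tag{1.2}$$

**Theorem B.** *(i) Every $\lambda\ge\lambda_*$ has exactly one mode, and it is strictly decreasing in $\lambda$.*

*(ii) For every $\lambda\ge\lambda_*$, the $N$-th order golden rule coefficient $\Gamma$, defined in (5.6), is nonzero.*

Part (i) shows that the two thresholds $\lambda_{\sup}$ and $\Lambda_{\inf}$ of [1] coincide, which was left open there. Since $\mu\to0$, every order $N\ge2$ occurs, and infinitely many $\lambda$ satisfy $(N-1)\mu=\frac12$.

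The radiation mechanism is that of Sigal [9] and Soffer–Weinstein [6]; for higher order golden rules see also [10]. We do not use Hamiltonian normal forms. We work with the Fourier transform in time and bound the radiation by the energy, a viewpoint used by Komech and Komech [11].

Besides standard ODE and spectral theory, Theorem A uses the free Strichartz estimate (2.3) and the Christ–Kiselev lemma [13]. The latter says that an integral operator bounded from $L^p_t$ to $L^q_t$, with $p<q$, stays bounded after retarded truncation. Implicit constants may depend on $\lambda$.

## 2. Coordinates and orbital stability

Put
$$s=\log\tanh\tfrac r2\in(-\infty,0),\qquad x=e^{2s},\qquad X=1-x,\qquad m=\sinh^2r=\frac1{\sinh^2s}=\frac{4x}{X^2}.$$
A prime on a function denotes $d/dx$. In integrals over $y$ we write $Y=1-y$. Let
$$\mathfrak H=L^2(m\,ds),\qquad\mathcal X=L^2(ds),\qquad\mathcal Y=L^2(ds)\cap L^\infty .$$
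Then $\mathcal H=H^1_0(ds)\times\mathfrak H$. The space $\mathcal Y$ is a Banach algebra, and $\|g\|_{\mathcal Y}^2\lesssim\|g\|_{\mathcal X}\|g\|_{H^1}$.

Write $Q=Q_\lambda$, $J=\sin Q=Q_s$ and $W=2J^2$. Note that $J\lesssim e^s$. The perturbation $\varphi=\psi-Q$ satisfies
$$m\varphi_{tt}-\varphi_{ss}+\varphi=W\varphi+\mathcal N(\varphi), \tag{2.1}$$
$$\mathcal N(\varphi)=\sin2Q\,\sin^2\varphi+\cos2Q\,(\varphi-\tfrac12\sin2\varphi)=\sum_{d\ge2}c_d(s)\varphi^d .$$
Thus $L_0=m^{-1}(1-\partial_s^2)$, $L=L_0-W/m$, and
$$|\partial_\varphi\mathcal N|\lesssim e^s|\varphi|+\varphi^2. \tag{2.2}$$
We write $\mathcal N_n(f_1,\dots,f_{n-1})$ for the coefficient of $z^n$ in $\mathcal N(\sum_{j\ge1}z^jf_j)$.

Let $\|\varphi\|_S=\|\varphi/\sinh r\|_{L^3_tL^6(\sinh^3r\,dr)}$, so that $\|\varphi\|_S^3=\|\varphi^3/m\|_{L^1\mathfrak H}$. The Strichartz estimate of Anker and Pierfelice [12], in the form of [1, Proposition 4.1 and Lemma 2.4], is
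$$\|\vec\varphi\|_{L^\infty\mathcal H}+\|\varphi\|_S\lesssim\|\vec\varphi(0)\|_{\mathcal H}+\|(\partial_t^2+L_0)\varphi\|_{L^1\mathfrak H}. \tag{2.3}$$

**Lemma 2.1.** *For small $\alpha$, equation (2.1) has a unique global solution in $C(\mathbb R;\mathcal H)\cap S_{\rm loc}$. Uniformly in $t$,*
$$\|\vec\varphi(t)\|_{\mathcal H}+\|(W\varphi+\mathcal N(\varphi))/m\|_{L^1([t,t+1];\mathfrak H)}\lesssim\alpha .$$

*Proof.* The functions $W/m$ and $e^s/\sqrt m$ are bounded. Hence (2.2), (2.3) and the contraction principle solve small data on a time interval of fixed length, with these bounds and with conservation of energy. The energy of $Q+\varphi$ minus that of $Q$ is
$$\tfrac12\|\varphi_t\|_{\mathfrak H}^2+\tfrac12\int\big(\varphi_s^2+(1-W)\varphi^2\big)ds+O(\|\varphi\|_{H^1}^3).$$
For $\lambda>0$ the integral equals $\int J^2((\varphi/J)_s)^2ds$, which is positive for $0\ne\varphi\in H^1_0$. It is a compact perturbation of $\|\varphi\|^2_{H^1}$, so it is coercive. For $\lambda=0$ this is trivial. Thus $\|\vec\varphi(t)\|_{\mathcal H}\lesssim\alpha$, and the local result can be iterated. ∎

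## 3. The mode

For $\lambda=0$ there is no mode. For $\lambda>0$ put
$$\varepsilon=\lambda^{-2},\qquad\Lambda=\log\frac1\varepsilon,\qquad\beta=\frac\varepsilon{x+\varepsilon},\qquad w=\frac x{(x+\varepsilon)^2},\qquad p=xw=(1-\beta)^2 .$$
Then $J^2=4\varepsilon w$, $p'=2\beta w$, and $\Lambda-1\le\int_0^1w\,dx\le\Lambda-1+2\varepsilon$. We have
$$m(L-\omega^2)(Ju)=-\frac{16\varepsilon x}J\mathcal M_\omega u,\qquad\mathcal M_\omega u:=(pu')'+\frac{\omega^2w}{X^2}u=w\Big(xu''+2\beta u'+\frac{\omega^2}{X^2}u\Big). \tag{3.1}$$
The Frobenius exponents are $0,-1$ at $x=0$ and $\sigma,1-\sigma$ at $x=1$, where
$$\sigma=\sigma(\omega)=\tfrac12+\sqrt{\tfrac14-\omega^2}.$$

Let $b_\omega$ be the solution of $\mathcal M_\omega b=0$ that is analytic at $0$ with $b_\omega(0)=1$. It satisfies
$$-pb_\omega'=\omega^2\int_0^xwY^{-2}b_\omega\,dy. \tag{3.2}$$
A number $\mu\in(0,\frac12]$ is a mode exactly when $b_\mu=O(X^{\sigma(\mu)})$. In that case $X^{-\sigma}b_\mu$ is analytic on $[0,1]$. The exponents also show that $L$ has no eigenvalue in $[\frac14,\infty)$.

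For any $u$, put $h=X^{-\sigma}u$ and $\Phi=pX^{2\sigma}h'$. Direct differentiation gives
$$\Phi'=X^\sigma\mathcal M_\omega u-kX^{2\sigma-1}h,\qquad k:=\omega^2w-\sigma p'=\sigma w(1-\sigma-2\beta). \tag{3.3}$$

**Lemma 3.1.** *Let $\mu$ be a mode, $a=b_\mu$ and $\sigma=\sigma(\mu)$.*

*(a) We have $\varepsilon<\frac13$. For $0<\omega\le1$, $b_\omega$ decreases on $[0,\varepsilon]$ and $b_\omega(\varepsilon)\ge1-\omega^2/2$.*

*(b) On $(0,1)$ we have $a>0$ and $0<-a'\le\sigma a/X$. There is no other mode.*

*(c) If $\mu\le\frac14$, then $\Lambda\ge\mu^{-2}-\frac14$.*

*Proof.* Let $x_1$ be the last zero of $a$ in $(0,1)$, or $0$ if there is none. There is no smooth $g>0$ on $[x_1,1]$ for which $v=X^{1/2}g$ satisfies $\mathcal M_{1/2}v<0$ on $(x_1,1)$. Otherwise Green's identity would give
$$0<-\int_{x_1}^1|a|\,\mathcal M_\mu v\,dx=-(pv|a'|)(x_1)\le0 .$$
We use this with the formula
$$\mathcal M_{1/2}(X^{1/2}g)=wX^{1/2}\Big[xg''+\Big(2\beta-\frac xX\Big)g'+\frac{1/4-\beta}Xg\Big].$$

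(a) Taking $g=1$ shows $\varepsilon<\frac13$. The function $w$ increases on $[0,\varepsilon]$. So, as long as $b_\omega>0$ there, (3.2) gives $0<-b_\omega'\le\omega^2X^{-2}$. Integrating proves (a).

(b) By (a), either $x_1=0$ or $x_1>\varepsilon$. In the second case take $g=(x-\varepsilon)/\sqrt x$. Then $xg''+2\beta g'=-g/(4x)$ and $xg'\ge g/2$, so the bracket is negative, a contradiction. Thus $a>0$, and $a'<0$ by (3.2).

The functions belonging to two different modes would be orthogonal for the weight $wX^{-2}$, by Green's identity. Both are positive, so the mode is unique.

In (3.3) with $u=a$, the function $\Phi$ vanishes at both ends, and $1-\sigma-2\beta$ is increasing. So $k$ changes sign once, from negative to positive, at some $x_c$. Hence $\Phi\ge0$, which says $-a'\le\sigma a/X$.

(c) We have $\int kX^{\sigma-1}a\,dx=0$ and $k\,(a-a(x_c))\le0$. Hence $\int kX^{\sigma-1}dx\ge0$, which gives
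$$(1-\sigma)\int_0^1wX^{\sigma-1}dx\ge\int_0^1p'dx=(1+\varepsilon)^{-2}.$$
Now $\sigma>0.933$, so $(1-\sigma)^{-1}=\mu^{-2}-\sigma^{-1}\ge\mu^{-2}-1.072$. Since $w\le1/x$,
$$\int_0^1w(X^{\sigma-1}-1)\,dx\le\sum_{j\ge1}\frac{1-\sigma}{j(j-1+\sigma)}\le\frac{1-\sigma}\sigma\cdot\frac{\pi^2}6<0.12 .$$
Therefore $\mu^{-2}-1.072\le\Lambda-0.88+\varepsilon(3\Lambda+4)$. The last term is less than $3$, so $\Lambda\ge12$. It is then less than $0.001$, and (c) follows. ∎

*Proof of Theorem B(i).* Suppose $\lambda$ has the mode $\mu$, and let tildes refer to $\tilde\lambda>\lambda$. Then $\tilde{\mathcal M}_\mu a=2\tilde w(\tilde\beta-\beta)a'>0$. Put $\zeta=(1+j^{-1}\log X)_+$. The quadratic form of $\tilde L-\mu^2$ at $\tilde J\zeta a$ is a positive multiple of
$$\int\tilde p\,\zeta'^2a^2dx-\int\zeta^2a\,\tilde{\mathcal M}_\mu a\,dx .$$
The first term is $O(1/j)$, so the form is negative for large $j$. Hence $\tilde L$ has an eigenvalue below $\mu^2$. Since $\lambda_*$ has a mode by [1], Lemma 3.1(b) completes the proof. ∎

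## 4. The golden rule

The next proposition says that the $N$-th harmonic of the mode must radiate.

**Proposition 4.1.** *Let $\mu$ be the mode and $\phi_1=Ja$. There are no real bounded functions $\phi_2,\dots,\phi_N$ that solve*
$$m(L-n^2\mu^2)\phi_n=\mathcal N_n(\phi_1,\dots,\phi_{n-1}),\qquad2\le n\le N, \tag{4.1}$$
*and for which $|\phi_n|+X|\phi_n'|$ is, as $x\to1$, $O(X^{1/2})$ when $n<N$ and $O(X)$ when $n=N$.*

Suppose throughout this section that such functions exist.

Each $\phi_n/\sqrt x$ is then analytic at $x=0$. Indeed, $c_d$ is a multiple of $\sin2Q$ for even $d$ and of $\cos2Q$ for odd $d$. Inductively, $x^{-3/2}\mathcal N_n$ is analytic. By (3.1) and the Frobenius method, (4.1) has a solution of the form $J\cdot(\text{analytic})$. Any bounded solution differs from it by a multiple of $Jb_{n\mu}$.

### 4.1. The case $N=2$

Let $\omega=2\mu\in(\frac12,1]$ and $b=b_\omega$. Pair (4.1) with $Jb$ and use $c_2=2J_s$. This gives
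$$\int_0^1a^2b\,(J^4)'\,dx=0. \tag{4.2}$$
We show that the integral is positive.

The function $b$ oscillates near $1$. Let $x_0>\varepsilon$ be its first zero and $x_1>x_0$ its first critical point. On $[0,x_0]$ we have $b\le a$ by Sturm comparison, and on $[x_0,x_1]$ we have $b\le0$. Hence, on $[0,x_1]$,
$$(p(b-4a)')'=4\mu^2wX^{-2}(a-b)\ge0,$$
so $b\ge4a-3$ there. At $x_1$ this gives $a^2|b|\le a^2(3-4a)\le\frac14$.

Next we show $x_1\ge\frac13$. On $[x_0,x_1]$ the function $-pb'$ decreases from some $B>0$ to $0$. With $\tau=x/\varepsilon$,
$$w|b|\le Bw\int_\varepsilon^x\frac{dy}p=B\,\frac{\tau^2+2\tau\log\tau-1}{(\tau+1)^2}\le2B .$$
Thus $B=\omega^2\int_{x_0}^{x_1}wX^{-2}|b|\,dx\le2Bx_1/(1-x_1)$, which gives $x_1\ge\frac13$.

For $x\ge\frac13$,
$$\big(b^2+\omega^{-2}xX^2b'^2\big)'=\omega^{-2}Xb'^2(1-3x-4\beta X)\le0 .$$
So $|b|\le|b(x_1)|$ on $[x_1,1)$. It follows that $a^2b\le\frac14$ on $[x_0,1)$.

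On $[0,x_0]$ the function $a^2b$ decreases, and $c:=(a^2b)(\varepsilon)\ge(\frac78)^2\cdot\frac12>\frac14$ by Lemma 3.1(a). Therefore $a^2b-c$ has the sign of $\varepsilon-x$, and so does $(J^4)'$. The integral in (4.2) is at least $cJ^4|_{x=1}>0$. This is a contradiction.

### 4.2. A linear estimate for $N\ge3$

Now $\mu\le\frac14$ and $N\mu\le\frac34$. Lemma 3.1(c) gives $\Lambda\ge4(N-1)^2-\frac14\ge15.75$ and $\mu^{-2}\le\Lambda+\frac14$. Put $\vartheta=\varepsilon\Lambda^2$. Since $e^{-15.75}<1.45\cdot10^{-7}$,
$$\vartheta\le4\cdot10^{-5},\qquad\vartheta\Lambda\le6\cdot10^{-4},\qquad\vartheta\mu^{-2}\le6\cdot10^{-4},\qquad N\le\Lambda/5. \tag{4.3}$$
We will use $X^{-\tau}\le1+xX^{-\tau}$ for $0\le\tau\le1$. Together with $xp'\le2\beta$, it gives
$$\int_0^1\beta X^{-1/2}dx\le\varepsilon(\Lambda+3),\qquad\frac1{p(1)}\int_0^1p'X^{-1/2}dx\le1.0001. \tag{4.4}$$
Define $\|u\|_*=\sup_{0\le x<1}\max(X^{-1/2}|u|,\,X^{1/2}|u'|)$.

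**Lemma 4.2.** *We have $\|a\|_*\le1.12$.*

*Let $2\le n\le N$, $\omega=n\mu$ and $\sigma=\sigma(\omega)$. Suppose that $u$ is smooth on $[0,1)$, $\|u\|_*<\infty$, and $|\mathcal M_\omega u|\le Bp'/X$. Put $I=\int_0^1X^\sigma\mathcal M_\omega u\,dx$.*

*(a) If $n<N$, then $(n^2-\frac32)|u(0)|\le|I|+4\vartheta B$ and $\|u\|_*\le4B$.*

*(b) If $n=N$ and $|u|+X|u'|=O(X)$, then $|I|\le10\vartheta B$.*

*Proof.* We treat $u=a$ as the case $n=1$, $B=0$. Let $\tau=\operatorname{Re}\sigma\in[\frac12,1)$, and note $|\sigma|\le1$.

In (3.3), $\Phi'=O(X^{\tau-1})$ and $\Phi(0)=0$. Also $\Phi(1)=0$. This is immediate unless $\omega=\frac12$, and in that case a nonzero limit would make $h=X^{-1/2}u$ unbounded. Hence $h'=O(X^{-\tau})$, $h$ is bounded, and
$$I=\int_0^1kX^{2\sigma-1}h\,dx. \tag{4.5}$$

Let $H(x)=\sup_{[x,1)}|h|$ and $H=H(0)$. Put $\nu=4$ on $[0,\varepsilon]$ and $\nu=2\beta/p=2\varepsilon(x+\varepsilon)/x^2$ on $[\varepsilon,1]$. We claim that
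$$|h'|\le\omega^2\frac{\log(1/x)}XH(x)+\nu\,(2BX^{-\tau}+\Lambda H). \tag{4.6}$$

For $x\le\varepsilon$, integrate (3.3) from $0$. There $w\le p'$, so $|h'|\le X^{-3}(B+2H)$, which suffices.

For $x\ge\varepsilon$, integrate from $1$. Since $p'(y)\le2\varepsilon(y+\varepsilon)^{-2}$,
$$\int_x^1w\le\log\frac1x,\qquad\int_x^1p'\le2\beta X,\qquad\int_x^1p'Y^{\tau-1}\le4\beta X^\tau .$$
The last bound is Chebyshev's inequality for the oppositely monotone functions $2\varepsilon(y+\varepsilon)^{-2}$ and $Y^{\tau-1}$. Now use $1/p\le1+\nu$ and $1+\omega^2X^{-1}\log(1/x)\le\Lambda$. This proves (4.6).

We have $\int_0^1\nu\le2\varepsilon(\Lambda+3)$ and $x\nu\le4\varepsilon$, so $\int_0^1\nu X^{-\tau}\le2\varepsilon(\Lambda+3+\frac2{1-\tau})$. For $2\le n<N$ we have $(1-\tau)^{-1}\le\omega^{-2}\le(\Lambda+\frac14)/4$. Let $\mathcal D$ be the integral of the second term in (4.6). Then
$$\mathcal D\le8\varepsilon\Lambda B+3\vartheta H\quad(n<N),\qquad\mathcal D\le6\varepsilon\Lambda B+3\vartheta H\quad(n=N).$$
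Recall that $\int_0^1X^{-1}\log(1/x)\,dx=\pi^2/6$ and $\int_0^1X^{-1}\log^2x\,dx<2.41$.

*Proof of (b).* Here $h(1)=0$. Gronwall's inequality gives $H\le e^{3\pi^2/32}\mathcal D\le2.53\,\mathcal D$, so $H\le16\varepsilon\Lambda B$. Also $\int|k|\le\frac9{16}(\Lambda-1+2\varepsilon)+1\le0.6\Lambda$. Now (b) follows from (4.5).

*The bound for $a$.* For $n<N$ we have $H\le|u(0)|+\frac{\pi^2}6\omega^2H+\mathcal D$. For $n=1$ this gives $H\le1.12$, and Lemma 3.1(b) gives $\|a\|_*\le1.12$.

*Proof of (a).* The same inequality gives
$$H\le1.7\,(|u(0)|+8\varepsilon\Lambda B). \tag{4.7}$$
Since $X\le X^{2\sigma-1}\le1$, we have $\Theta:=\int kX^{2\sigma-1}dx\ge\omega^2(\Lambda-2)-\sigma$. By (4.5),
$$|I-\Theta u(0)|\le\int_0^1|h'(x)|\int_x^1|k|\,dy\,dx .$$
Against the first term of (4.6), bound the inner integral by $\omega^2\log(1/x)+2\beta X$. Against the second, bound it by $\Lambda/3$. As $\int_0^1\beta\log(1/x)\,dx\le\vartheta$, we obtain
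$$|I-\Theta u(0)|\le(2.41\omega^4+0.001)H+3\vartheta B\le(1.03\omega^2+0.002)|u(0)|+4\vartheta B .$$
Since $3.03\omega^2+\sigma=4.03\sigma-3.03\sigma^2<1.341$, this yields
$$(\omega^2\Lambda-1.35)\,|u(0)|\le|I|+4\vartheta B .$$
Now $\omega^2\Lambda\ge n^2-\frac1{16}$, which proves the first assertion.

By (4.4) the right side is at most $1.001B$, and $\omega^2\Lambda\ge3.93$. So (4.7) gives $\omega^2\Lambda H\le2.6B$. In particular $X^{-1/2}|u|\le H\le B$. Integrating the equation from $0$ gives
$$X^{1/2}|u'|\le\frac Bp\int_0^xp'Y^{-1/2}dy+\omega^2H\frac{X^{1/2}}p\int_0^xwY^{-3/2}dy .$$
The quantities $p^{-1}\int_0^xp'Y^{-1/2}$ and $p^{-1}\int_0^xw$ are averages of increasing functions with respect to $dp$. They are therefore at most their values at $x=1$, which are at most $1.0001$ and $\Lambda$.

Finally, $wY^{-3/2}\le w+\frac32pY^{-3/2}$. So the second term is at most $\omega^2H\,[X^{1/2}\Lambda+3(1-X^{1/2})]\le2.6B$. Thus $\|u\|_*\le4B$. ∎

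### 4.3. The case $N\ge3$

**Step 1: stereographic coordinates.** We work with power series in $z$ modulo $z^{N+1}$, and a subscript $n$ denotes the coefficient of $z^n$. Put $\delta=\mu z\partial_z$. The system (4.1) says that $\psi=Q+\sum z^n\phi_n$ solves (1.1) with $\partial_t=i\delta$. Then $\rho=\cot(\psi/2)$ satisfies
$$m\rho_{tt}-\rho_{ss}+\rho=\frac{2\rho}{1+\rho^2}\,(m\rho_t^2-\rho_s^2+\rho^2).$$

Write $\rho=\sqrt{\varepsilon/x}\;\ell$ and $\ell=1+v$. With $\varphi=\psi-Q$,
$$\ell=\frac{1-\sqrt{x/\varepsilon}\,\tan(\varphi/2)}{1+\sqrt{\varepsilon/x}\,\tan(\varphi/2)}.$$
Hence each $v_n$ is smooth on $[0,1)$ with $\|v_n\|_*<\infty$. Moreover $v_1=-a$ and $|v_N|+X|v_N'|=O(X)$.

With $R=(1+\beta(\ell^2-1))^{-1}$, the equation becomes
$$xv''+X^{-2}\delta^2v=2\beta R\ell\,\big(X^{-2}(\delta v)^2+xv'^2-\ell v'\big).$$
Let $F=(pv')'+wX^{-2}\delta^2v$, so that $F_n=\mathcal M_{n\mu}v_n$. The equation has the two equivalent forms
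$$F=p'R\,\Big[\ell\big(X^{-2}(\delta v)^2+xv'^2\big)-(1-\beta)(\ell^2-1)v'\Big], \tag{4.8}$$
$$F=K'+p'X^{-2}A-xp'R^3\ell v'^2. \tag{4.9}$$
Here
$$K=p(1-R^2)v',\qquad A=\frac{1-R^2}{2\beta}\,\delta^2v+R^3\ell(\delta v)^2,\qquad\frac{1-R^2}{2\beta}=\tfrac12R(1+R)(\ell^2-1).$$
To obtain (4.9), use $(pR^2v')'=wR^2\,[xv''+2\beta R\ell^2v'-4\beta Rx\ell v'^2]$.

**Step 2: a priori bounds.** Define series with nonnegative coefficients and no constant term by
$$\mathsf V=1.12z+9\mathsf U,\qquad\mathsf U=\frac{\mathsf V^2}{1-9\mathsf V}.$$
Then $\mathsf U_2<1.26$ and $\mathsf U_3=27\cdot1.12^3<38$. At $z=1/61$ the defining iteration preserves $0\le\mathsf V\le1/36$. Hence $\mathsf U_n\le61^n/900$.

We prove $\|v_n\|_*\le\mathsf V_n$ for $n<N$ by induction. Lemma 4.2 gives the case $n=1$.

Let $2\le n\le N$ and assume the bound for all $j<n$. The $n$-th coefficients on the right of (4.8) and (4.9) involve only these $v_j$. When estimating them we may discard the other coefficients of $v$, and use $j\mu\le\frac12$. Write $\preceq$ for coefficientwise majorization in absolute value. Then
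$$v\preceq X^{1/2}\mathsf V,\qquad v'\preceq X^{-1/2}\mathsf V,\qquad\delta^iv\preceq2^{-i}X^{1/2}\mathsf V,$$
$$\ell^2-1\preceq2X^{1/2}\mathsf V(1+\mathsf V),\qquad R\preceq\mathsf R:=(1-2\mathsf V-\mathsf V^2)^{-1}.$$
Since $(1+\mathsf V)\mathsf R\preceq(1-3\mathsf V)^{-1}$, we have $\mathsf V^2(1+\mathsf V)\mathsf R^3\preceq\mathsf U$. Consequently
$$|F_n|\le(\tfrac14+x+2X)\frac{p'}X\mathsf U_n\le\frac94\frac{p'}X\mathsf U_n, \tag{4.10}$$
$$|K_n|\le4\beta\mathsf U_n,\qquad|A_n|\le\tfrac34X\mathsf U_n,\qquad|(xp'R^3\ell v'^2)_n|\le2\beta X^{-1}\mathsf U_n. \tag{4.11}$$
If $n<N$, Lemma 4.2(a) gives $\|v_n\|_*\le9\mathsf U_n=\mathsf V_n$. This closes the induction, and (4.10)–(4.11) hold for all $n\le N$.

**Step 3: reduction to the values at $x=0$.** Put $q=-v|_{x=0}=z+q_2z^2+\cdots$. Let $A^0$ be $A$ with $v$ replaced by $-q$. We use the elementary integrals
$$\int_0^\infty\Big(\frac x{(x+\varepsilon)^2}-\frac x{(x+c)^2}\Big)dx=\log\frac c\varepsilon,\qquad\int_0^\infty\frac{2x\,dx}{(x+c)^3}=\frac1c,$$
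with $c=\varepsilon(1-q)^2$. They give
$$\int_0^\infty p'A^0dx=2(\delta^2q)\log\frac1{1-q}+\frac{(\delta q)^2}{1-q}=:\mu^2\,\Xi .$$

Let $I_n=\int_0^1X^\sigma F_n\,dx$ with $\sigma=\sigma(n\mu)$. We claim that
$$|I_n-\mu^2\Xi_n|\le2\vartheta\,\mathsf U_n. \tag{4.12}$$

Use (4.9). After one integration by parts, its first and third terms contribute at most $6\mathsf U_n\int\beta X^{-1/2}dx$.

For the middle term, $A_n$ is a polynomial of degree at most $n$ in $v_1,\dots,v_{n-1}$. By Step 2, the polynomial with the absolute values of its coefficients is at most $\frac34\mathsf U_n$ at $(\mathsf V_j)$, for every $\beta\in[0,1]$. Since $|v_j(x)-v_j(0)|\le2x\mathsf V_j$, we get $|A_n-A_n^0|\le\frac32nx\,\mathsf U_n$. Also $|1-X^{2-\sigma}|\le2x$. Hence
$$p'\,|X^{\sigma-2}A_n-A_n^0|\le\tfrac32(n+1)\,xp'X^{-1/2}\mathsf U_n\le3(n+1)\beta X^{-1/2}\mathsf U_n .$$

Finally, $\int_1^\infty p'|A_n^0|\,dx\le\frac32\varepsilon\mathsf U_n$. By (4.4), the total error is at most $[(3n+9)(\Lambda+3)+\frac32]\varepsilon\mathsf U_n$. As $n\le\Lambda/5$, this proves (4.12).

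Put $E_n=25\vartheta\mu^{-2}\mathsf U_n$. Lemma 4.2 with $B=\frac94\mathsf U_n$, together with (4.12), gives
$$(n^2-\tfrac32)|q_n|\le\mu^2(|\Xi_n|+E_n)\quad(2\le n<N),\qquad|\Xi_N|\le E_N. \tag{4.13}$$

* If $N=3$, then $E_2<0.02$ and $E_3\le0.57$ by (4.3).
* If $N\ge4$, then $\Lambda\ge35$ and $N\le\Lambda/8$. Thus $E_n\le\frac{25}{900}\Lambda^2(\Lambda+\frac14)e^{-0.48\Lambda}<0.02$ for all $n\le N$.

**Step 4: positivity of $\Xi_N$.** Expanding and symmetrizing,
$$\Xi_n=\sum_{d\ge2}\ \sum_{n_1+\dots+n_d=n}\frac{n^2+\sum n_i^2}{d(d-1)}\;q_{n_1}\cdots q_{n_d},$$
where all $n_i\ge1$. The term with all $n_i=1$ equals $t_n=\frac{n+1}{n-1}$.

Every other weight is at most $t_n\prod n_i^2$. Indeed, put $j=n-d+1\ge2$. Then $\prod n_i\ge j$ and $\sum n_i^2\le j^2+d-1$, so the weight is at most $\frac{2j^2}{d(d-1)}+\frac{2j}d+1$. For $d=2$ this is at most $j(j+2)=t_nj^2$. For $d\ge3$ it is at most $j^2$.

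Let $\eta=5\mu^2\le\frac5{4(N-1)^2}$, and suppose that $j^2|q_j|\le\eta$ for $2\le j<n$. There are $\binom n{2i}$ compositions of $n$ with exactly $i$ parts larger than $1$, as the generating function $(1-z)/((1-z)^2-\eta z^2)$ shows. Omitting the composition with one part, we get
$$|\Xi_n-t_n|\le t_n\Delta_n,\qquad\Delta_n=\sum_{i\ge1}\binom n{2i}\eta^i-\eta .$$
Here $\Delta_2=0$ and $\Delta_3=2\eta\le\frac58$. In general, $\binom N2-1\le\frac9{16}(N-1)^2$, and $\binom N{2i}\le(N-1)^{2i}/(2i)!$ for $i\ge2$. Hence
$$\Delta_n\le\frac{45}{64}+\sum_{i\ge2}\frac{(5/4)^i}{(2i)!}<0.78 .$$

For $n<N$, (4.13) now bounds $n^2|q_n|$ by $1.6\cdot3.02\,\mu^2$ if $n=2$, and by $1.2\cdot3.58\,\mu^2$ if $n\ge3$. Both are less than $\eta$. By induction the supposition holds up to $n=N$.

Therefore $\Xi_3\ge\frac34>E_3$ if $N=3$, and $\Xi_N\ge0.22>E_N$ if $N\ge4$. This contradicts (4.13) and proves Proposition 4.1. ∎

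## 5. Resolvent estimates

Write $\hat f(\omega)=\int e^{-it\omega}f\,dt$ and $D=-i\partial_t$. The *spectrum* of a function of $t$ is the support of its Fourier transform. The function is *band-limited* if its spectrum is compact.

For $\operatorname{Im}\omega<0$ let
$$\mathcal K(\omega)=(L_0-\omega^2)^{-1}m^{-1},\qquad\mathcal R(\omega)=(L-\omega^2)^{-1}m^{-1}=(1-\mathcal KW)^{-1}\mathcal K,$$
and let $\kappa=\sqrt{\frac14-\omega^2}$ with $\operatorname{Re}\kappa>0$. For real $\omega$ we take boundary values. We write $\kappa=i\xi$ when $|\omega|\ge\frac12$. For $\omega>\frac12$ the spectral densities are
$$\mathcal E_0=-\tfrac{2\omega}\pi\operatorname{Im}\mathcal K,\qquad\mathcal E=-\tfrac{2\omega}\pi\operatorname{Im}\mathcal R .$$

With respect to $ds$, the kernel of $\mathcal K$ is $e_\omega(s_<)j_\omega(s_>)$, where $s_<$ and $s_>$ are the smaller and larger argument. Here $e_\omega$ and $j_\omega$ solve $(L_0-\omega^2)y=0$, $e_\omega$ is bounded near $r=0$, $\sqrt{\sinh r}\,j_\omega\sim e^{-\kappa r}$ at infinity, and $(\partial_se_\omega)j_\omega-e_\omega\partial_sj_\omega=1$.

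**Lemma 5.1.** *(a) Near every real $\omega$, $\mathcal K$ is an analytic function of $\kappa$ with values in the bounded operators $\mathcal X\to\mathcal Y$. For real $\omega$ and $G\in\mathcal Y$, as $x\to1$,*
$$\mathcal KG=\Big(\int e_\omega G\,ds\Big)j_\omega+O(X^{3/2}), \tag{5.1}$$
*and the derivative of the remainder is $O(X^{1/2})$.*

*(b) For real $\omega$, $\|\mathcal K\|_{\mathcal X\to\mathcal X}\le4$. The operator $\mathcal KW$ is compact on $\mathcal X$, and its norm tends to $0$ as $|\omega|\to\infty$.*

*(c) $\langle\mathcal E_0G,G\rangle_{\mathcal X}=\frac{2\omega\xi}\pi|\langle G,e_\omega\rangle_{\mathcal X}|^2$. As operators on $\mathcal X$, $\|\mathcal E_0\|\lesssim\omega^2$ and $\|e^s\mathcal E_0e^s\|\lesssim1$.*

*Proof.* Let a tilde denote multiplication by $\sqrt{\sinh r}$. The free equation becomes
$$\tilde y_{rr}=(\kappa^2+V)\tilde y,\qquad V=\frac3{4\sinh^2r}=3\sum_{n\ge1}ne^{-2nr}.$$

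For real $\omega$, $|\tilde j|$ is nonincreasing in $r$. For real $\kappa$ this follows from convexity. For $\kappa=i\xi$ we use the classical third order equation $y_{rrr}=4(V-\xi^2)y_r+2V_ry$ for $y=|\tilde j|^2$ (compare [14]). The convergent expansion $y=\sum d_ne^{-2nr}$ has $d_0=1$ and
$$2n(n^2+\xi^2)d_n=3\sum_{i=1}^ni(2n-i)d_{n-i}.$$
So the $d_n$ are positive, and they decrease with $|\xi|$.

In particular $\tilde j$ does not tend to $0$ at the origin. Hence the normalization of $e_\omega$ is possible, and $\tilde e=\tilde j\int_0^r\tilde j^{-2}$. The kernel is therefore bounded by
$$\frac{r_<}{\sqrt{\sinh r_<\sinh r_>}}\le\sqrt{\frac{\sinh r_<}{\sinh r_>}}\le e^{-(s_>-s_<)/2}. \tag{5.2}$$

For real $\xi\ne0$, $\tilde e$ is a multiple of a real function. Hence $\tilde e=(\overline{\tilde j}-c\tilde j)/(2i\xi)$ with $|c|=1$, and a Wronskian computation gives the formula in (c). The quantity $|\tilde e_r|^2+(\xi^2-V)|\tilde e|^2$ increases to $1$ as $r\to\infty$. Also $|\tilde e|\le r$ and $Vr^2\le\frac34$. Thus $|\tilde e|\le\min(r,2/|\xi|)$.

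This gives the bounds in (c). It also shows that the kernel tends to $0$ pointwise as $|\omega|\to\infty$. Part (b) follows from (5.2), Schur's test, and dominated convergence in the Hilbert–Schmidt norm.

For (a), the two solutions depend analytically on $\kappa$. Locally uniformly for $\operatorname{Re}\kappa>-\frac14$, they satisfy $e_\omega=O(e^s)$ and $j_\omega=O(e^{-s})$ as $s\to-\infty$. As $x\to1$,
$$j_\omega=O(X^{1/2+\operatorname{Re}\kappa}),\qquad e_\omega=O\big(X^{1/2-|\operatorname{Re}\kappa|}\log(2/X)\big),$$
with one more factor $X^{-1}$ for the derivatives. So the kernel is $O(e^{-(s_>-s_<)})$, which gives analyticity. The remainder in (5.1) is $\int_s^0[e_\omega(s)j_\omega(s_1)-j_\omega(s)e_\omega(s_1)]G(s_1)\,ds_1$, which obeys the stated bounds. ∎

**Lemma 5.2.** *For real $\omega$, $1-\mathcal KW$ is invertible on $\mathcal X$ unless $|\omega|$ is the mode. At $\omega=\mu$ its null space is contained in $\mathbb C\phi_1$.*

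*Outside any neighborhood of $\pm\mu$, the operators $(1-\mathcal KW)^{-1}$, $\mathcal R$ and $e^s\mathcal Ee^s$ are uniformly bounded on $\mathcal X$, and $\mathcal R:\mathcal X\to\mathcal Y$ is analytic in $\kappa$.*

*The density $\mathcal E$ is locally bounded on $[\frac12,\infty)$ unless $\mu=\frac12$. In that case $\|\mathcal E\|\lesssim(\omega-\frac12)^{-1/2}$ near $\frac12$.*

*Proof.* A null vector is bounded, so it is a multiple of the real function $Jb_{|\omega|}$. By (5.1) it equals $cj_\omega+O(X^{3/2})$. If $|\omega|>\frac12$, reality forces $c=0$, and then the solution vanishes. If $|\omega|\le\frac12$, a nonzero null vector makes $|\omega|$ a mode.

The Fredholm alternative and Lemma 5.1 give the remaining assertions, except the last, through the identities
$$\mathcal R=\mathcal K+\mathcal KW\mathcal R,\qquad\mathcal E=(1+\mathcal RW)\,\mathcal E_0\,(1+\mathcal RW)^*$$
and the boundedness of $We^{-s}$.

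If $\mu=\frac12$, analytic Fredholm theory shows that $\mathcal E$ is meromorphic in $\xi$ at $0$. Spectral measures are finite and $\omega\,d\omega=\xi\,d\xi$, so the pole is at most simple. ∎

**Lemma 5.3.** *Let $\mathcal F$ be $\mathcal K$ or $\mathcal R$, restricted in the second case to $\omega\ne\pm\mu$.*

*(a) For a smooth compactly supported $\chi$, $(\chi\mathcal F)(D)$ is convolution with a kernel of norm $O(\langle t\rangle^{-3/2})$ from $\mathcal X$ to $\mathcal Y$.*

*(b) Fix $\omega_0$. If $\gamma$ is small and $G$ has spectrum within $\gamma$ of $\omega_0$, then for $1\le q\le\infty$,*
$$\|(\mathcal F(D)-\mathcal F(\omega_0))G\|_{L^q\mathcal Y}\lesssim\gamma^{1/2}\|G\|_{L^q\mathcal X}.$$

*Proof.* Away from $\pm\frac12$, $\mathcal F$ is smooth. Near $\frac12$ it equals $\mathcal F_1+(\frac12-\omega+i0)^{1/2}\mathcal F_2$ with smooth $\mathcal F_1,\mathcal F_2$, and similarly near $-\frac12$. This gives (a). For (b), insert a cutoff of width $2\gamma$ and rescale $\omega-\omega_0$ by $\gamma$. Rescaling does not change the $L^1$ norm of the kernel. ∎

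### Space-time estimates

Let $\zeta$ be a bounded real function on $(\frac12,\infty)$, extended by zero. Stone's formula gives
$$\Big\|\zeta(\sqrt L)\int e^{-it\sqrt L}\frac{G(t)}m\,dt\Big\|_{\mathfrak H}^2=\int\zeta^2\,\langle\mathcal E(\omega)\hat G(\omega),\hat G(\omega)\rangle_{\mathcal X}\,d\omega, \tag{5.3}$$
and likewise for $L_0$ and $\mathcal E_0$. By Lemma 5.1(c) and duality, for every free wave $\varphi^0$ and every $G$,
$$\|\varphi^0\|_{L^2\mathcal X}\lesssim\|\vec\varphi^{\,0}(0)\|_{\mathcal H},\qquad\Big\|\int e^{-it\sqrt{L_0}}\frac{e^sG}m\,dt\Big\|_{\mathfrak H}\lesssim\|G\|_{L^2\mathcal X}. \tag{5.4}$$

Suppose $G\in L^2\mathcal X$ has compact time support and $G/m\in L^1\mathfrak H$. The retarded solution of $(\partial_t^2+L_0)\varphi=G/m$ is eventually free, so it lies in $L^2\mathcal X$. Taking Fourier transforms in $\operatorname{Im}\omega<0$ and passing to the real axis identifies it with $\mathcal K(D)G$. Thus (2.3), (5.4), the Christ–Kiselev lemma and approximation give, for $G_1,G_2\in L^2\mathcal X$,
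$$\|\mathcal K(D)(e^sG_1+G_2)\|_S\lesssim\|G_1\|_{L^2\mathcal X}+\|G_2/m\|_{L^1\mathfrak H}. \tag{5.5}$$

### The coefficient $\Gamma$

Starting from $\phi_1=Ja$, define for $2\le n\le N$
$$\phi_n=\mathcal R(n\mu)\,\mathcal N_n(\phi_1,\dots,\phi_{n-1}),\qquad\Gamma=\big\langle W\phi_N+\mathcal N_N(\phi_1,\dots,\phi_{N-1}),\,e_{N\mu}\big\rangle_{\mathcal X}. \tag{5.6}$$

*Proof of Theorem B(ii).* We have $\phi_n=\mathcal K(n\mu)(W\phi_n+\mathcal N_n)$, and $\phi_n$ is real for $n<N$. If $\Gamma=0$, then (5.1) shows that $\phi_2,\dots,\phi_{N-1},\operatorname{Re}\phi_N$ contradict Proposition 4.1. ∎

## 6. Local decay

Let $\varphi$ be the solution from Lemma 2.1. For finite $T>0$ put
$$f=1_{[0,T]}\varphi,\qquad G=Wf+\mathcal N(f).$$
Let $\varphi^0$ and $\varphi^T$ be the free waves that agree with $\vec\varphi$ at times $0$ and $T$. Duhamel's formula gives, on all of $\mathbb R$,
$$f=f_0+\mathcal K(D)G,\qquad f_0=1_{t>0}\varphi^0-1_{t>T}\varphi^T. \tag{6.1}$$
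By (5.4), $f_0$ is $O(\alpha)$ in $L^2\mathcal X\cap L^\infty H^1$, hence also in $L^q\mathcal Y$ for $q\ge4$.

If there is no mode, Lemma 5.2 gives $\|f\|_{L^2\mathcal X}\lesssim\alpha+\alpha\|f\|_{L^2\mathcal X}$. The proposition below then holds with $N=1$ and $U=u_1=0$.

Assume now that there is a mode. Fix an even real $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Take $\gamma>0$ so small that $10N\gamma$ is less than $\mu$ and less than every nonzero $|n\mu-\frac12|$, $n\in\mathbb Z$. Put $\chi_\pm(\omega)=\chi((\omega\mp\mu)/\gamma)$ and $\mathcal T=(1-\chi_+-\chi_-)\mathcal R$. Define
$$u^\pm=\chi_\pm(D)f,\qquad u_1=u^++u^-,$$
$$\mathcal N_n=\mathcal N_n(u_1,\dots,u_{n-1}),\qquad u_n=\mathcal T(D)\mathcal N_n\quad(2\le n\le N),\qquad U=\sum_{n=1}^Nu_n .$$
The spectra of $u_n$ and $\mathcal N_n$ lie within $n\gamma$ of $\{-n\mu,(2-n)\mu,\dots,n\mu\}$. By Lemma 5.3(a), these definitions also make sense for $T=\infty$, and all these functions are bounded in $\mathcal Y$.

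**Proposition 6.1.** *For $\gamma$ small, and then $\alpha$ small, uniformly in $T\in(0,\infty]$,*
$$\|u_n\|_{L^{2N/n}\mathcal Y}\lesssim\alpha^{n/N},\qquad\|U\|_{L^{2N}\mathcal Y}\lesssim\alpha^{1/N},$$
$$\|f-U\|_{L^2\mathcal X}+\Big\|\mathcal N(f)-\sum_{2\le n<N}\mathcal N_n\Big\|_{L^2\mathcal X}\lesssim\alpha .$$

*Proof.* It suffices to treat finite $T$. Indeed, as $T\to\infty$ all the functions converge pointwise in $t$ by dominated convergence, and Fatou's lemma applies.

For finite $T$ all norms below are finite. Let $Z=\|u^+\|_{L^{2N}\mathcal Y}$. In this proof, constants depend on $\gamma$ only when written $C_\gamma$, and $\alpha$ is small in terms of $\gamma$.

**Step 1: the remainder.** By Hölder's inequality and Lemma 5.3(a),
$$\|u_n\|_{L^{q/n}\mathcal Y}\le C_\gamma\|u_1\|_{L^q\mathcal Y}^n\qquad(2N\le q\le\infty).$$
Since $\|u_1\|_{L^\infty\mathcal Y}\lesssim\alpha$, we get $\|U\|_{L^\infty\mathcal Y}\le C_\gamma\alpha$ and $\|U\|_{L^{2N}\mathcal Y}\le C_\gamma Z$.

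By Taylor's theorem, $\mathcal N(U)-\sum_{n=2}^N\mathcal N_n$ is pointwise bounded by a finite sum of products $C|u_{n_1}\cdots u_{n_j}|$ with $d=\sum n_i>N$. Each has $L^2\mathcal X$ norm at most $C_\gamma\|u_1\|^d_{L^{2d}\mathcal Y}\le C_\gamma\alpha Z^N$. Also $|\mathcal N(f)-\mathcal N(U)|\le C_\gamma\alpha|f-U|$.

By (6.1),
$$f-U=\big[(1-\chi_+-\chi_-)(1-\mathcal KW)^{-1}\big](D)f_0+\mathcal T(D)\Big(\mathcal N(f)-\sum_{n=2}^N\mathcal N_n\Big).$$
Both multipliers are bounded on $L^2\mathcal X$ by Lemma 5.2. Absorbing the small term gives
$$\|f-U\|_{L^2\mathcal X}+\Big\|\mathcal N(f)-\sum_{n=2}^N\mathcal N_n\Big\|_{L^2\mathcal X}\le C_\gamma\alpha(1+Z^N). \tag{6.2}$$
Interpolating with $L^\infty\mathcal X$ gives $\|f\|_{L^{2N}\mathcal X}\le C_\gamma(1+Z)$.

**Step 2: the top harmonic.** From (6.1),
$$(1-\mathcal K(\mu)W)u^+=(\mathcal K(D)-\mathcal K(\mu))Wu^++\chi_+(D)\big(f_0+\mathcal K(D)\mathcal N(f)\big).$$
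By Lemma 5.3, the right side is $O(\Delta)$ in $L^{2N}\mathcal Y$, where
$$\Delta=\gamma^{1/2}Z+C_\gamma\alpha(1+Z).$$

The operator $1-\mathcal K(\mu)W$ annihilates $\phi_1$, because $\phi_1-\mathcal K(\mu)W\phi_1$ is a multiple of both $e_\mu$ and $j_\mu$. By Lemma 5.2 it is bounded below on $\phi_1^\perp$ in $\mathcal X$. It is then also bounded below there in $\mathcal Y$, since $\mathcal K:\mathcal X\to\mathcal Y$. So, with $z(t)=\langle u^+(t),\phi_1\rangle_{\mathcal X}/\|\phi_1\|_{\mathcal X}^2$,
$$\|u^+-z\phi_1\|_{L^{2N}\mathcal Y}\lesssim\Delta,\qquad\|z\|_{L^{2N}}\lesssim Z\lesssim\|z\|_{L^{2N}}+\Delta. \tag{6.3}$$

Define $u_n^+$ and $\mathcal N_n^+$ by the same recursion as $u_n$ and $\mathcal N_n$, starting from $u_1^+=u^+$. Their spectra lie within $n\gamma$ of $n\mu$, where $\mathcal T=\mathcal R$ for $n\ge2$. Induction, Hölder's inequality and Lemma 5.3(b) give, with the $\phi_n$ of (5.6),
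$$\|u_n^+\|_{L^{2N/n}\mathcal Y}\lesssim Z^n,\qquad\|u_n^+-z^n\phi_n\|_{L^{2N/n}\mathcal Y}\lesssim\Delta Z^{n-1}.$$
The same estimates hold for $\mathcal N_n^+$, with $\mathcal N_n(\phi_1,\dots,\phi_{n-1})$ in place of $\phi_n$. Note that Lemma 5.3(b) applies even when $n\mu=\frac12$.

**Step 3: the radiated energy.** Duhamel's formula and Lemma 2.1 give $\|\int e^{-it\sqrt{L_0}}G/m\,dt\|_{\mathfrak H}\lesssim\alpha$. Let $\Omega=[N\mu-N\gamma,N\mu+N\gamma]$. By (5.3) for $L_0$ and Lemma 5.1(c),
$$\int_\Omega|\langle\hat G(\omega),e_\omega\rangle_{\mathcal X}|^2d\omega\lesssim\alpha^2 .$$

By (6.2), $G$ equals $WU+\sum\mathcal N_n$ up to an error of size $C_\gamma\alpha(1+Z^N)$ in $L^2\mathcal X$. The only part of this sum whose spectrum meets $\Omega$ is $Wu_N^++\mathcal N_N^+$. Moreover, $z^N$ has spectrum in $\Omega$, and $\|e_\omega-e_{N\mu}\|_{\mathcal X}\lesssim\gamma$ there. Step 2 and Plancherel's theorem now give
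$$|\Gamma|\,\|z\|_{L^{2N}}^N\lesssim\Delta Z^{N-1}+C_\gamma\alpha(1+Z^N).$$

Since $\Gamma\ne0$, (6.3) and Young's inequality yield
$$Z^N\le C\gamma^{1/2}Z^N+C_\gamma\alpha(1+Z^N).$$
Fix $\gamma$ small and then take $\alpha$ small. We obtain $Z^N\lesssim\alpha$, and Step 1 gives all the assertions. ∎

Interpolation gives $\|f\|_{L^{2N}\mathcal X}\lesssim\alpha^{1/N}$. With time reversal, this proves (1.2).

## 7. Scattering

From now on $\gamma$ is fixed. If there is no mode, take any small $\gamma$.

### 7.1. High frequencies

**Lemma 7.1.** *For $T=\infty$ we can write $\mathcal N(f)=G_0+e^sG_1+G_2$ with $G_1\in L^2\mathcal X$ and $G_2/m\in L^1\mathfrak H$. The function $G_0$ has spectrum in $[-8N,8N]$, and $\|G_0(t)/m\|_{\mathfrak H}$ is bounded and tends to $0$ as $t\to\infty$.*

*Proof.* First take any $T\le\infty$, and put $f_M=\chi(D/M)f$ for $M\ge1$.

The distribution $(\partial_t^2+L_0)f$ equals $G/m$ plus Dirac masses and their first derivatives at the endpoints, with coefficients that are $O(\alpha)$ in $\mathfrak H$. By Lemma 2.1, $\|L_0f_M\|_{L^\infty\mathfrak H}\lesssim_M\alpha$. The kernel of $\mathcal K(0)$ is $e^{s_<}\sinh|s_>|$, so Cauchy–Schwarz gives
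$$|f_M|\le e^s(|s|+\tfrac12)^{1/2}\|L_0f_M\|_{\mathfrak H}\lesssim_M e^{s/2}. \tag{7.1}$$

Let $l=f_4$, $M=20N$, $g=f-f_M$, and $G_0=\sum_{d=2}^{N+1}c_dl^d$. The spectrum of $U$ lies in $[-2,2]$. Hence Proposition 6.1 shows that $|l|^N$, $f-l$ and $f_M-l$ are $O(\alpha)$ in $L^2\mathcal X$. By Taylor's theorem, (2.2) and (7.1),
$$|\mathcal N(f)-G_0|\lesssim e^s\big(|l|^N+|f-l|+|f_M-l|\big)+|g|^3 .$$
This gives the decomposition, with $\|G_1\|_{L^2\mathcal X}\lesssim\alpha$ and $|G_2|\lesssim|g|^3$.

Now let $T$ be finite, and apply $1-\chi(D/M)$ to (6.1). This operator annihilates $Wl$ and $G_0$, so
$$g=(1-\chi(D/M))\Big[f_0+\mathcal K(D)\big(W(f-l)+e^sG_1+G_2\big)\Big].$$
By (2.3) and (5.5), $\|g\|_S\lesssim\alpha+\|g\|_S^3$. The norm $\|g\|_S$ is continuous in $T$ and vanishes at $T=0$. Hence $\|g\|_S\lesssim\alpha$. By Fatou's lemma this also holds for $T=\infty$, so $G_2/m\in L^1\mathfrak H$.

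Finally, $|G_0|\lesssim e^s|l|$, so $\|G_0/m\|_{\mathfrak H}\lesssim\|l\|_{\mathcal X}$. This tends to $0$ because $l$ is band-limited and lies in $L^{2N}\mathcal X$. ∎

### 7.2. Convergence of the Duhamel integral

We first record a nonresonance principle.

**(NR)** *Let $F\in L^\infty(\mathbb R;\mathfrak H)$ tend to $0$ as $t\to\infty$, and take values in the spectral subspace of $\sqrt L$ for an interval $I$. If the spectrum of $F$ is at positive distance from $I$, then $\int_0^{t_1}e^{-it\sqrt L}F\,dt$ converges as $t_1\to\infty$.*

Indeed, the spectrum of $F_1=e^{-it\sqrt L}F$ avoids a neighborhood of $0$. Choose $\rho\in L^1(\mathbb R)$ with $\hat\rho=1/(i\omega)$ outside a smaller neighborhood. Then $\rho*F_1$ is a primitive of $F_1$, and it tends to $0$.

If $\zeta$ has bounded support, then $\zeta(\sqrt L)m^{-1}$ is bounded from $\mathcal X$ to $\mathfrak H$, because $\|g\|_{\mathcal X}\lesssim\|\sqrt Lg\|_{\mathfrak H}$. Each $\mathcal N_n$ is band-limited and lies in $L^{2N/n}\mathcal X$, so it tends to $0$. Thus (NR) applies to $\zeta(\sqrt L)\mathcal N_n/m$ whenever the spectrum of $\mathcal N_n$ misses $\operatorname{supp}\zeta$.

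Take $T=\infty$ and put $\Psi=\varphi_t+i\sqrt L\varphi$. Then
$$e^{-it_1\sqrt L}\Psi(t_1)-\Psi(0)=\int_0^{t_1}e^{-it\sqrt L}\frac{\mathcal N(f)}m\,dt, \tag{7.2}$$
and both sides are bounded in $\mathfrak H$. Take a smooth partition of unity $\zeta_1+\zeta_2+\zeta_3=1$ on $[\frac12,\infty)$, with supports in
$$[\tfrac12,\tfrac12+4N\gamma],\qquad[\tfrac12+3N\gamma,11N],\qquad[10N,\infty).$$
We show that each $\zeta_i(\sqrt L)$, applied to (7.2), converges as $t_1\to\infty$.

**The piece $\zeta_3$.** Use Lemma 7.1. The term $G_2$ converges absolutely. The term $e^sG_1$ converges by (5.3) and Lemma 5.2. The term $G_0$ converges by (NR).

**The piece $\zeta_2$.** By Proposition 6.1, $\mathcal N(f)$ is $\sum_{n<N}\mathcal N_n$ plus an element of $L^2\mathcal X$. The latter converges by (5.3), since $\mathcal E$ is bounded on $\operatorname{supp}\zeta_2$. Each $\mathcal N_n$ converges by (NR).

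**The piece $\zeta_1$.** If there is no mode, or if $(N-1)\mu<\frac12$, the argument for $\zeta_2$ applies. Two cases remain.

*Case 1: $(N-1)\mu=\frac12$ and $N\ge3$.* The same argument handles every term except $F=\mathcal N_{N-1}$. This term lies in $L^{2N/(N-1)}\mathcal X\cap L^\infty\mathcal X\subset L^3\mathcal X$. Its contribution $A(t_1)$ is bounded, because (7.2) and all the other contributions are bounded.

The operator $\operatorname{Im}\mathcal R$ vanishes just below $\frac12$. So, by Lemma 5.3(a), the Fourier transform of $\zeta_1^2\mathcal E$ is $O(\langle t\rangle^{-3/2})$. For $t_2>t_1$, the polarized form of (5.3) gives
$$|\langle A(t_1),A(t_2)-A(t_1)\rangle|\lesssim\int_0^{t_1}\!\!\int_{t_1}^{t_2}\frac{\|F(t)\|_{\mathcal X}\|F(\tau)\|_{\mathcal X}}{\langle t_1-t\rangle^{3/4}\langle\tau-t_1\rangle^{3/4}}\,d\tau\,dt\lesssim\|F\|_{L^3\mathcal X}\|F\|_{L^3((t_1,\infty);\mathcal X)} .$$
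Hence, uniformly in $t_2>t_1$ as $t_1\to\infty$,
$$\|A(t_2)\|^2=\|A(t_1)\|^2+\|A(t_2)-A(t_1)\|^2+o(1).$$
This implies $\liminf\|A\|\ge\limsup\|A\|$, so the bounded function $\|A\|$ converges. The same identity then shows that $A$ is Cauchy.

*Case 2: $\mu=\frac12$ and $N=2$.* By Lemma 5.2 and the Hardy–Littlewood–Sobolev inequality, the right side of (5.3) with $\zeta=\zeta_1$ is at most $C\|G\|^2_{L^{4/3}\mathcal X}$ for any source $G$.

We have $u_1\in L^4\mathcal Y$ and $f-u_1\in L^2\mathcal X\cap L^\infty H^1\subset L^4\mathcal Y$. Therefore
$$|\mathcal N(f)-c_2u_1^2|\lesssim|f-u_1|\,(|f|+|u_1|)+|f|^3\in L^{4/3}\mathcal X,$$
and this part converges. The remaining term $c_2u_1^2=\mathcal N_2$ has spectrum within $2\gamma$ of $\{0,\pm1\}$. It converges by (NR).

### 7.3. Proof of Theorem A

Suppose $L$ has the eigenvalue $\mu^2$. The function $\varphi$ lies in $L^{2N}\mathcal X$, and it is bounded and Lipschitz in $t$ with values in $\mathfrak H$. Hence $\varphi(t)\rightharpoonup0$ in $\mathfrak H$. So $c(t)=\langle\varphi(t),\phi_1\rangle_{\mathfrak H}$ tends to $0$. Its second derivative $-\mu^2c+\langle\mathcal N(\varphi),\phi_1\rangle_{\mathcal X}$ is bounded, so $\dot c\to0$ as well.

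Together with §7.2, this shows in all cases that
$$\|\vec\varphi(t)-\vec\varphi_L(t)\|_{\mathcal H}\to0\qquad(t\to\infty),$$
where $\varphi_L$ solves $\partial_t^2\varphi_L+L\varphi_L=0$ with data in the spectral subspace $\sqrt L>\frac12$.

It remains to see that $\varphi_L$ is asymptotic to a free wave. If its data have spectral support in a compact subset of $(\frac12,\infty)$, then $\varphi_L\in L^2\mathcal X$ by (5.3) and duality. Thus $W\varphi_L\in e^sL^2\mathcal X$, and its Duhamel integral with respect to $L_0$ converges by (5.4). Such data are dense in the subspace, and both linear flows are uniformly bounded on $\mathcal H$. So the conclusion holds for $\varphi_L$ in general.

This proves scattering as $t\to+\infty$, and time reversal gives $t\to-\infty$. ∎
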